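\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{defn}{\begin{Defn}\rm}{\end{Defn}}
\newenvironment{rem}{\begin{Remark}\rm}{\end{Remark}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}%
  {\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\sub}{\subseteq}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Evol}{Evol}
\DeclareMathOperator{\evol}{evol}
\DeclareMathOperator{\id}{id}
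\begin{document}
\begin{center}
{\Large\bf Continuous Homomorphisms between Regular\\[2mm]
Fr\'echet--Lie Groups Need Not Be Smooth}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract.}
We answer Milnor's question on automatic smoothness in the negative, and
determine exactly which moduli of continuity force a homomorphism of Lie
groups to be smooth: the H\"older moduli and no others. Every other concave
modulus is obeyed by a nowhere differentiable homomorphism from the circle to
a regular Fr\'echet--Lie group. We also construct an abelian Lie group
modelled on $\R^\N$ which has a continuous non-smooth homomorphism to~$\R$
and no exponential function. In the positive direction, continuity does imply
smoothness if the domain is regular and the target is modelled on a Fr\'echet
space with a dominating norm.\\[3mm]
{\footnotesize
{\bf AMS Subject Classification.} 22E65 (main), 46T20, 46K05, 58B25.\\[2mm]
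{\bf Keywords and Phrases.} Infinite-dimensional Lie group, automatic
smoothness, modulus of continuity, regular Lie group, exponential function,
dominating norm, convenient calculus.}

\section*{Introduction}
One of the problems that Milnor listed in 1982 asks whether every continuous
homomorphism between Lie groups modelled on complete locally convex spaces is
smooth \cite{Mi1}. It recurs as the Automatic Smoothness Problem (FP10) of
Neeb's survey \cite{Nee}. The answer is affirmative if both groups are locally
exponential \cite[Thm.\,IV.1.18]{Nee}. For general groups, the best results
known to us are due to Gl\"ockner: H\"older continuous homomorphisms are
smooth, both in Milnor's setting \cite{HOL} and in convenient differential
calculus \cite{CON}.

We settle how far the H\"older hypothesis can be relaxed. By a
{\em modulus\/} we mean a continuous, concave, non-decreasing function
$\omega\colon[0,\infty[\,\to[0,\infty[$ which vanishes at~$0$ and nowhere
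else. A map is called $h_\omega$ if it sends smooth curves to curves which
have, locally and up to constants, the modulus of continuity~$\omega$
(Definition~\ref{homega}). Let $\T\sub\C^\times$ be the circle group. We prove
(Theorem~\ref{main}):\\[3mm]
{\bf Main Theorem.} {\em For a modulus $\omega$, the following are equivalent:
\begin{itemize}
\item[\rm(a)] $\omega(t)=O(t^\alpha)$ as $t\to0$, for some $\alpha\in\,]0,1]$.
\item[\rm(b)] Every $h_\omega$-homomorphism between Lie groups in the sense of
convenient differential calculus is smooth.
\item[\rm(c)] Every $h_\omega$-homomorphism from $\T$ to a regular
Fr\'echet--Lie group is differentiable at some point.
\end{itemize}}
\noindent
The implication (a)$\Rightarrow$(b) is the theorem of \cite{CON}; what is new
is (c)$\Rightarrow$(a). Taking $\omega(t)=1/\log(1/t)$ for small~$t$, we see
that {\em Milnor's question has a negative answer, even for one-parameter
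subgroups of regular Fr\'echet--Lie groups}. For Fr\'echet spaces the two
differential calculi agree, so this applies to both.

Instead of the domain, one can make the target one-dimensional
(Theorem~\ref{thmA}):\\[3mm]
{\bf Theorem A.} {\em The topological group $c_0\times\R^\N$ carries a Lie
group structure, modelled on~$\R^\N$, for which there is no exponential
function and for which some continuous homomorphism to $\R$ is not
smooth.}\\[3mm]
In particular, this Fr\'echet--Lie group is not regular. The first Lie groups
with complete model spaces which are not regular, or lack an exponential
function, were found recently by Han and Saluta \cite{HaS}. Their groups are
non-abelian and their model spaces are not metrizable. We know of no earlier
Fr\'echet or abelian example with complete model space.\footnote{A remark at
the end of \cite[\S2]{HaS} says that connected abelian Lie groups with Mackey
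complete model space are quotients of their Lie algebras, hence regular. In
\cite{MiT} this description is obtained assuming a smooth exponential
function. Theorem~A shows that the assumption is needed.}

For a large class of groups, on the other hand, the H\"older hypothesis can be
dropped altogether (Theorem~\ref{thmB}):\\[3mm]
{\bf Theorem B.} {\em Let $G$ be a regular or locally exponential Lie group,
and $H$ be a Lie group modelled on a Fr\'echet space with property {\rm(DN)}.
Then every continuous homomorphism $G\to H$ is smooth.}\\[3mm]
Property (DN) holds for all tame Fr\'echet spaces, such as spaces of smooth
sections of vector bundles over compact manifolds. By the Main Theorem and
Theorem~A, neither the hypothesis on~$H$ nor the one on~$G$ can be
omitted.\\[3mm]
{\bf Strategy of proof.} The counterexample for the Main Theorem is obtained
in two steps.
\begin{itemize}
\item We give conditions on a Fr\'echet $*$-algebra~$\cA$ under which the
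loops in its unitary group $U(\cA)$ form a regular Lie group. The group
$U(\cA)$ itself need not be known to be a manifold.
\item We construct algebras which meet these conditions and whose unitary
groups contain a non-differentiable circle.
\end{itemize}
{\bf The core idea.} Given integers $\lambda_n\to\infty$, consider the
Fr\'echet algebra of all sequences which are $O(\lambda_n^\ve)$ for every
$\ve>0$. In it, $t\mapsto(e^{i\lambda_nt})_n$ is a continuous one-parameter
group. It is not differentiable, since $(i\lambda_n)_n$ grows too fast. The
obstacle is that the unitary group $\T^\N$ of this algebra is not locally
contractible. We therefore let the sequences take values in an algebra whose
unitary group can be contracted by a polynomial formula. For the resulting
algebra~$\cA$, the contraction identifies the loops in $U(\cA)$ with the paths
starting at~$1$, and the logarithmic derivative identifies such paths with the
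elements of a Fr\'echet space. So the loop group has a global chart, and it
contains the bad circle among its constant loops.

Several ingredients are classical. The contraction combines an infinite
repetition argument, as in Kuiper's theorem \cite{Kui}, with the use of tensor
flips familiar from operator algebras (cf.\ \cite{EfR}). Theorem~A uses
functions on $c_0$ which locally depend on finitely many coordinates
(cf.\ \cite{BoF}); that $c_0\times\R^\N$ is merely {\em homeomorphic\/}
to $\R^\N$ is a case of the Anderson--Kadec theorem \cite{BeP}. Theorem~B
starts from the expansion of the squaring map used in \cite{HOL}, and ends
with an application of the theorem proved there.\\[3mm]
{\bf Organization of the paper.} Section~\ref{secprel} fixes the setting.
Theorems B and~A are proved in Sections~\ref{secDN} and~\ref{secab}, which are
independent of the rest. Sections~\ref{secloop} and~\ref{secalg} carry out the
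two steps above, and Section~\ref{secmain} contains the Main Theorem and its
consequences.

\section{Preliminaries}\label{secprel}
We write $\N=\{1,2,\ldots\}$ and $I=[0,1]$.
\begin{numba}
Unless the convenient setting is mentioned, smoothness is meant as in
\cite{Mi2}. Thus a map $F$ on an open subset of a locally convex space is
$C^1$ if it is continuous and its directional derivatives define a continuous
map $(x,v)\mapsto dF(x,v)$; it is $C^{r+1}$ if moreover $dF$ is~$C^r$.
Continuous multilinear maps are smooth, and a map into $\R^\N$ is smooth if
its components are. For Fr\'echet spaces this notion coincides with convenient
smoothness, and the $c^\infty$-topology is the given topology (see \cite{KaM},
\cite{Nee}).
\end{numba}
\begin{numba}\label{taylor}
Let $F$ be smooth near~$x_0$ and $q$ be a continuous seminorm on its range
space. By Taylor's formula and the continuity of $dF$ and $d^2F$, there is a
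continuous seminorm~$p$ such that the open $p$-ball of radius~$1$ about $x_0$
lies in the domain of~$F$ and, for $x,y$ in this ball,
\[
q(F(x)-F(y))\le p(x-y),\qquad
q\big(F(x)-F(x_0)-dF(x_0,x-x_0)\big)\le p(x-x_0)^2
\]
(cf.\ \cite[\S1]{HOL}).
\end{numba}
\begin{numba}
For a smooth curve $c$ in a Lie group~$G$, let $\delta c=c^{-1}c'$ be its left
logarithmic derivative. The group is {\em regular\/} if each
$\xi\in C^\infty(I,L(G))$ equals $\delta c$ for a (necessarily unique) smooth
curve $c$ with $c(0)=1$, and $\evol(\xi):=c(1)$ depends smoothly on~$\xi$.
Regular groups have a smooth exponential function. A Lie group is
{\em locally exponential\/} if it has a smooth exponential function which is a
local diffeomorphism at~$0$.
\end{numba}
\begin{defn}\label{homega}
Let $\omega$ be a modulus. A curve $c$ in a locally convex space is $H_\omega$
if, for each continuous seminorm~$q$, every parameter value has a
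neighbourhood on which $q(c(t)-c(s))\le C\omega(|t-s|)$ for some
constant~$C$. A map $f$ between convenient manifolds is $h_\omega$ if, for
each smooth curve~$c$, the curve $f\circ c$ is continuous in the
$c^\infty$-topology and $H_\omega$ in every chart.
\end{defn}
For $\omega(t)=t^\alpha$ these are the $h_\alpha$-maps of \cite{CON}. By
{\bf\ref{taylor}}, smooth maps between open subsets of Fr\'echet spaces take
$H_\omega$-curves to $H_\omega$-curves. We shall quote the main theorems of
\cite{CON} and \cite{HOL}:
\begin{thm}[Gl\"ockner]\label{known}
Let $f\colon G\to H$ be a homomorphism and $\alpha\in\,]0,1]$.
\begin{itemize}
\item[\rm(a)] If $G$ and $H$ are convenient Lie groups and $f$ is $h_\alpha$,
then $f$ is conveniently smooth.
\item[\rm(b)] Let $G$ and $H$ be Lie groups, with $L(H)$ Mackey complete. Let
$f$ be continuous and $g$ be its expression in charts taking the identity
elements to~$0$. Suppose that for each continuous seminorm~$q$ on $L(H)$ there
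are a continuous seminorm $p$ on $L(G)$ and $C>0$ such that $g(v)$ is defined
and $q(g(v))\le Cp(v)^\alpha$ whenever $p(v)<1$. Then $f$ is smooth.
\end{itemize}
\end{thm}

\section{Continuity suffices if there is a dominating norm}\label{secDN}
We compare how fast the powers of a small element leave an identity
neighbourhood in the target with how slowly they do so in the domain.

Following Vogt \cite{Vog}, a Fr\'echet space has {\em property\/} (DN) if it
has a continuous norm $\|.\|$ such that for each continuous seminorm~$q$ there
is a continuous seminorm $\tilde q$ with
\begin{equation}\label{DN}
q(x)^2\le\|x\|\,\tilde q(x)\qquad\mbox{for all $x$.}
\end{equation}
The tame spaces of \cite{Ham} have this property: they embed in spaces of
Banach-valued sequences with norms $\|x\|_n=\sum_ke^{nk}\|x_k\|$, and
$\|x\|_n^2\le\|x\|_0\|x\|_{2n}$.
\begin{la}\label{fast}
Let $H$ be a Lie group whose model space satisfies {\rm(\ref{DN})}, and $\psi$
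be a chart with $\psi(1)=0$. There is an identity neighbourhood $V$ in the
domain of~$\psi$ such that $\|\psi(y)\|\le(2/3)^j$ whenever $j\ge0$ and
$y^{2^i}\in V$ for $i=0,\ldots,j$.
\end{la}
\begin{proof}
Put $S(x):=\psi(\psi^{-1}(x)^2)$ for $x$ near~$0$. As $dS(0,x)=2x$, we find
$q$ such that $S(x)$ is defined and $\|S(x)-2x\|\le q(x)^2$ for $q(x)<1$. Two
applications of (\ref{DN}) give a continuous seminorm $r$ with
$q(x)^4\le\|x\|^3r(x)$. Let $V$ correspond under $\psi$ to the set where
$q(x)<1$, $r(x)<1$ and $\|x\|<\frac14$. On this set
$\|S(x)-2x\|\le\|x\|^{3/2}\le\frac12\|x\|$, so $\|S(x)\|\ge\frac32\|x\|$.
Hence $(3/2)^j\|\psi(y)\|\le\|\psi(y^{2^j})\|\le1$.
\end{proof}
\begin{la}\label{slow}
Let $G$ be regular or locally exponential, and $W\sub G$ be an identity
neighbourhood. There are a chart $\phi$ with $\phi(1)=0$, a continuous
seminorm $p$ and $m\in\N$ such that $\phi^{-1}(v)$ is defined and
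$\phi^{-1}(v)^k\in W$ whenever $k\in\N$ and $k^mp(v)<1$.
\end{la}
\begin{proof}
In the locally exponential case, let $\phi$ be a local inverse of $\exp$ and
$m=1$. Now let $G$ be regular and $\phi$ have convex image. By continuity of
$\evol$, there are $m\in\N$ and a continuous seminorm $r$ such that
$\evol(\xi)\in W$ whenever
\[
N(\xi):=\max_{0\le i<m}\,\sup_{s\in I}\,r(\xi^{(i)}(s))<1 .
\]
Fix a smooth $\rho\colon I\to I$ which is $0$ near~$0$ and $1$ near~$1$. Set
$c_v(s):=\phi^{-1}(\rho(s)v)$ and $\xi_v:=\delta c_v$. Since $\xi_v(s)$ is
smooth in $(v,s)$, the map $v\mapsto\xi_v$ is smooth into $C^\infty(I,L(G))$,
and $\xi_0=0$. So {\bf\ref{taylor}} gives $p$ with $N(\xi_v)\le p(v)$ for
$p(v)<1$. The curve given by $\phi^{-1}(v)^i\,c_v(ks-i)$ on
$[\frac ik,\frac{i+1}k]$, for $0\le i<k$, is smooth and joins $1$ to
$\phi^{-1}(v)^k$. Its logarithmic derivative $\xi$ equals $k\,\xi_v(ks-i)$ on
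that interval. Thus $N(\xi)\le k^mp(v)<1$, and
$\phi^{-1}(v)^k=\evol(\xi)\in W$.
\end{proof}
\begin{thm}\label{thmB}
If $G$ is regular or locally exponential and $H$ is modelled on a Fr\'echet
space with {\rm(DN)}, then each continuous homomorphism $f\colon G\to H$ is
smooth.
\end{thm}
\begin{proof}
Take $\psi$ and $V$ from Lemma~\ref{fast}, apply Lemma~\ref{slow} to
$W:=f^{-1}(V)$, and put $g:=\psi\circ f\circ\phi^{-1}$. If $2^{jm}p(v)<1$, the
two lemmas give $\|g(v)\|\le(2/3)^j$. Choosing $j$ maximal (or letting
$j\to\infty$ if $p(v)=0$), we get
\[
\|g(v)\|\le{\textstyle\frac32}\,p(v)^\beta\quad\mbox{for $p(v)<1$,}
\qquad\mbox{where }\beta:=m^{-1}\log_2(3/2).
\]
Given $q$, choose $\tilde q$ as in (\ref{DN}). As $g$ is continuous, there is
a continuous seminorm $p_1\ge p$ with $\tilde q(g(v))\le1$ for $p_1(v)<1$. For
these~$v$, we obtain $q(g(v))\le2p_1(v)^{\beta/2}$. The exponent does not
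depend on~$q$, so Theorem~\ref{known}\,(b) applies.
\end{proof}

\section{Continuous real characters need not be smooth}\label{secab}
Let $G$ be the additive topological group $c_0\times\R^\N$, with the norm
topology on the real Banach space~$c_0$. We give it a global chart in which
the coordinates coming from $\R^\N$ record how fast the sequence in $c_0$
tends to zero.
\begin{numba}\label{theta}
Fix a smooth even function $\chi\colon\R\to[0,\infty[$ which is non-decreasing
on $[0,\infty[$, vanishes on $[-\frac12,\frac12]$, and equals $t^2$ for
$|t|\ge1$. For $b\in\,]0,\infty[^n$, the set
\[
J_n(b):=\{t\in\R\colon n\chi(mt)<b_m\mbox{ for }m=1,\ldots,n\}
\]
is a bounded open interval about~$0$. On it, we define
\[
\theta_n(t,b):=t\prod_{m=1}^n\frac{b_m}{b_m-n\chi(mt)}\,.
\]
The product is at least~$1$, is non-decreasing in~$|t|$, and tends to $\infty$
at the endpoints. Hence $\partial_t\theta_n\ge1$, and $\theta_n(\cdot,b)$ maps
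$J_n(b)$ bijectively onto~$\R$. By the Inverse Function Theorem, its inverse
$\zeta_n(\cdot,b)$ defines a smooth function $\zeta_n$ on
$\R\times\,]0,\infty[^n$.
\end{numba}
\begin{numba}
For $(x,y)\in G$ and $m\le n$, put
\begin{equation}\label{bmn}
b_{m,n}:=e^{y_m}+\sum_{j\ge n}j\,\chi(mx_j).
\end{equation}
The sum is finite as $x_j\to0$. Since $b_{m,n}-n\chi(mx_n)=b_{m,n+1}>0$, we
can define $\phi\colon G\to\R^\N\times\R^\N$, $\phi(x,y):=(\xi,\eta)$, by
\begin{equation}\label{chart}
\xi_n:=\theta_n(x_n,b_{1,n},\ldots,b_{n,n}),\qquad\eta_n:=\log b_{n,n}.
\end{equation}
\end{numba}
\begin{la}\label{homeo}
\begin{itemize}
\item[\rm(a)] Near each point of~$G$, each component of $\phi$ is a smooth
function of finitely many of the coordinates $x_j,y_j$. For each $n$, we have
$\xi_n=x_n$ and $\eta_n=y_n$ on a neighbourhood of~$0$.
\item[\rm(b)] $\phi$ is a homeomorphism, and the components $x_n,y_n$ of
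$\phi^{-1}$ are smooth functions on $\R^\N\times\R^\N$.
\end{itemize}
\end{la}
\begin{proof}
(a) Given $m$, each point of $c_0$ has a neighbourhood on which
$|x_j|<\frac1{2m}$ for all $j$ beyond a fixed index. There, (\ref{bmn}) is a
fixed finite sum. If $\|x\|_\infty<\frac1{2n}$, all terms $\chi(mx_j)$ with
$m\le n$ vanish. Both assertions follow.

(b) By (a), $\phi$ is continuous. Given $(\xi,\eta)$, define recursively for
$n=1,2,\ldots$
\begin{equation}\label{rec}
b_{n,n}:=e^{\eta_n},\quad x_n:=\zeta_n(\xi_n,b_{1,n},\ldots,b_{n,n}),\quad
b_{m,n+1}:=b_{m,n}-n\chi(mx_n)\;\;(m\le n).
\end{equation}
By {\bf\ref{theta}}, all $b_{m,n}$ are positive, and each $x_n$ and $b_{m,n}$
is a smooth function of finitely many coordinates of $(\xi,\eta)$. For
$n\ge m$ we have $n\chi(mx_n)<b_{m,n}\le e^{\eta_m}$. Since $\chi(t)\ge1$ for
$|t|\ge1$, this shows that
\begin{equation}\label{tail}
|x_n|<1/m\qquad\mbox{for all }n\ge\max\{m,e^{\eta_m}\}.
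\end{equation}
Thus $x\in c_0$. The threshold in (\ref{tail}) is locally bounded in~$\eta$,
so $x$ depends continuously on $(\xi,\eta)$ in the supremum norm.

Let $N\ge2m$. On the open set where $e^{\eta_{2m}}<N$, (\ref{tail}) gives
$\chi(mx_n)=0$, and so $b_{m,n}=b_{m,N}$, for all $n\ge N$. Hence
$y_m:=\lim_n\log b_{m,n}$ exists and is a smooth function of $(\xi,\eta)$. By
construction (\ref{bmn}) and (\ref{chart}) hold, that is,
$\phi(x,y)=(\xi,\eta)$. Conversely, any preimage of $(\xi,\eta)$ satisfies
(\ref{rec}) and $y_m=\lim_n\log b_{m,n}$. So $\phi$ is bijective, and its
inverse has the asserted properties.
\end{proof}
\begin{thm}\label{thmA}
The global chart $\phi$ makes $G$ a Lie group modelled on
$\R^\N\times\R^\N\cong\R^\N$. This Lie group has no exponential function, and
the continuous homomorphism $f\colon G\to\R$, $f(x,y):=\sum_n2^{-n}x_n$, is
not smooth.
\end{thm}
\begin{proof}
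By Lemma~\ref{homeo}, a map from a manifold to $G$ is smooth if and only if it
is continuous and all its coordinates $x_n,y_n$ are smooth. The subtraction
map $G\times G\to G$ meets this criterion, so $G$ is a Lie group.

Every smooth one-parameter subgroup of $G$ is continuous, hence of the form
$t\mapsto(tv,tw)$ with $v\in c_0$. By Lemma~\ref{homeo}\,(a), its derivative
at~$0$ in the chart is $(v,w)$. Therefore
$((1,1,\ldots),0)\in\R^\N\times\R^\N=L(G)$ generates no one-parameter
subgroup.

Finally, the curve $c(t):=\big((\frac1n\arctan(n2^nt))_n,\,0\big)$ is
continuous in $G$ and has smooth coordinates. So it is smooth. But $f(c(0))=0$
and
\[
\frac{f(c(t))}t=\sum_{n=1}^\infty\frac{\arctan(n2^nt)}{n2^nt}
\;\longrightarrow\;\infty\qquad(t\to0),
\]
because each summand is positive and tends to~$1$.
\end{proof}
Being a Fr\'echet space, $c_0\times\R^\N$ also has its usual regular Lie group
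structure. Thus one topological group can carry two non-isomorphic
Fr\'echet--Lie group structures.

\section{Lie group structures on unitary loop groups}\label{secloop}
In this section, $\cA$ is a {\em Fr\'echet $*$-algebra}: a complex Fr\'echet
space with a continuous, associative, unital multiplication and a continuous
involution. Its seminorms need not be submultiplicative. We set
$U(\cA):=\{u\colon u^*u=uu^*=1\}$ and $\fu(\cA):=\{a\colon a^*=-a\}$. With
pointwise operations, $C(I,\cA)$, $C^1(I,\cA)$ and
\[
\cB:=\{b\in C^1(I,\cA)\colon b(0)=b(1)\}
\]
are again Fr\'echet $*$-algebras.
\begin{defn}
(a) We say that $\cA$ has {\em bounded evolution\/} if for each
$\xi\in C(I,\fu(\cA))$ there is a $C^1$-curve $c$ in $\cA$, with values in
$U(\cA)$, such that $c(0)=1$ and $c'=c\xi$, and if these curves form a bounded
subset of $C(I,\cA)$ when $\xi$ runs through a bounded set. We write
$\Evol(\xi):=c$.

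(b) A {\em contraction\/} for $\cA$ is a smooth map
$\kappa\colon\cA\to C^1(I,\cA)$ such that $\kappa(u)$ is a path in $U(\cA)$
from $u$ to~$1$, for each $u\in U(\cA)$.
\end{defn}
Consider the continuous real multilinear map
\[
Q\colon C(I,\cA)^3\times C^1(I,\cA)\to C^1(I,\cA),\qquad
Q(b,\zeta,c,d)(t):=\Big(\int_0^tb\,\zeta\,c^*\,ds\Big)\,d(t).
\]
If $b,c$ are unitary curves starting at~$1$ with $b'=b\eta$ and $c'=c\xi$,
where $\eta,\xi$ are skew-adjoint, then $(bc^*)'=b(\eta-\xi)c^*$. Hence
\begin{equation}\label{duh}
b-c=Q(b,\eta-\xi,c,c).
\end{equation}
In particular, $\Evol(\xi)$ is unique.
\begin{la}\label{evolsmooth}
If $\cA$ has bounded evolution, then
$\Evol\colon C(I,\fu(\cA))\to C^1(I,\cA)$ is smooth, and
\begin{equation}\label{devol}
d\Evol(\xi,\zeta)=Q(c,\zeta,c,c),\qquad\mbox{where $c=\Evol(\xi)$.}
\end{equation}
\end{la}
\begin{proof}
If $\eta_n\to\xi$, the curves $\Evol(\eta_n)$ are bounded in $C(I,\cA)$, so
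they converge to $c$ in $C^1(I,\cA)$ by (\ref{duh}). Thus $\Evol$ is
continuous. Now put $\eta=\xi+s\zeta$ in (\ref{duh}), divide by $s$ and let
$s\to0$. This gives (\ref{devol}), and shows that $\Evol$ is~$C^1$. If $\Evol$
is $C^r$, then so is $d\Evol$ by (\ref{devol}), whence $\Evol$ is $C^{r+1}$.
\end{proof}
\begin{la}\label{loopevol}
If $\cA$ has bounded evolution, then so does $\cB$.
\end{la}
\begin{proof}
Given $\Xi\in C(I,\fu(\cB))$, set $\xi_s(t):=\Xi(t)(s)$. Both $\xi_s(t)$ and
$\partial_s\xi_s(t)$ are continuous in $(s,t)$, so $s\mapsto\xi_s$ is a
$C^1$-curve in $C(I,\fu(\cA))$, with $\xi_0=\xi_1$. By Lemma~\ref{evolsmooth},
$b_s:=\Evol(\xi_s)$ is $C^1$ in~$s$, with $b_0=b_1$ and
\[
\partial_sb_s=Q(b_s,\partial_s\xi_s,b_s,b_s).
\]
Hence $Y(t)(s):=b_s(t)$ defines a continuous curve $Y$ in $U(\cB)$. Evaluating
at each~$s$, we see that $Y(t)=1+\int_0^tY\,\Xi$. So $Y$ is $C^1$ and
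$Y'=Y\Xi$. If $\Xi$ stays in a bounded set, then so do $\xi_s$ and
$\partial_s\xi_s$, uniformly in~$s$. The same then holds in $C(I,\cA)$ for
$b_s$, by hypothesis, and for $\partial_sb_s$, by the displayed formula. Thus
$Y$ stays bounded in $C(I,\cB)$.
\end{proof}
\begin{prop}\label{lie}
Suppose that $\cA$ has bounded evolution and a contraction~$\kappa$. Then
$H:=U(\cB)$, with the topology induced by~$\cB$, is a regular Lie group
modelled on the Fr\'echet space $E:=C(I,\fu(\cA))$. It has a global chart
$H\to E$ which is the restriction of a smooth map $\Phi\colon\cB\to E$, and
whose inverse $\Psi$ is smooth as a map into~$\cB$.
\end{prop}
\begin{proof}
We define smooth maps $\Phi\colon\cB\to E$ and $\Psi\colon E\to C^1(I,\cA)$ by
\begin{align*}
\Phi(b)&:={\textstyle\frac12}\big(w^*w'-(w')^*w\big),
&&\mbox{where }w:=b\,\kappa(b(1))^*,\\
\Psi(\xi)&:=c\,\kappa(c(1)),&&\mbox{where }c:=\Evol(\xi).
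\end{align*}
The path $b=\Psi(\xi)$ is unitary and equals $c(1)$ at both endpoints, so
$b\in H$. The associated $w$ is~$c$, whence $\Phi(b)=c^*c'=\xi$. Conversely,
let $b\in H$. Then $w$ is a unitary path with $w(0)=1$ and $w(1)=b(1)$, and
$\Phi(b)=w^*w'$. Hence $\Evol(\Phi(b))=w$ and
$\Psi(\Phi(b))=w\,\kappa(b(1))=b$.

So $\Phi|_H$ is a homeomorphism onto $E$ with inverse~$\Psi$, and we use it as
a chart. A map into $H$ is then smooth if and only if it is smooth as a map
into~$\cB$. The group operations are restrictions of the multiplication and
the involution of~$\cB$, so $H$ is a Lie group.

Let $\iota\colon L(H)\to\cB$ be the derivative at $1$ of the inclusion map. It
is continuous linear, and injective because $\Phi\circ\Psi=\id_E$.
Differentiating $Y^*Y=1$ shows that its image lies in $\fu(\cB)$. Since left
translations extend to continuous linear maps of~$\cB$, we have
$\iota\circ\delta Y=Y^*Y'$ for each smooth curve $Y$ in~$H$. Given
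$\eta\in C^\infty(I,L(H))$, let $Y$ be the evolution of $\iota\circ\eta$
in~$\cB$ (Lemma~\ref{loopevol}). It takes values in $H$, and is smooth because
$Y'=Y\cdot(\iota\circ\eta)$. Hence $\delta Y=\eta$. By Lemma~\ref{evolsmooth},
applied to~$\cB$, the endpoint $Y(1)$ is a smooth function of~$\eta$. Thus $H$
is regular.
\end{proof}

\section{Algebras with bounded evolution and a contraction}\label{secalg}
We first build an algebra $A$ of coefficients, in which evolutions grow at
most linearly, and then pass to sequences in~$A$.
\begin{numba}
For $j\in\N$, let $M_j$ be the $C^*$-algebra of all bounded operators on the
Hilbert tensor power $(\ell^2)^{\otimes j}$. We regard $M_j$ as a unital
subalgebra of $M_{j+1}$ via $a\mapsto a\otimes1$, and let $(M,\|.\|)$ be the
$C^*$-completion of $\bigcup_jM_j$. Put $M_0:=\{0\}$. For $a\in M$ and
$k\in\N$, set
\[
d_j(a):=\inf_{b\in M_j}\|a-b\|,\qquad|a|_k:=\sup_{j\ge0}\,(j+1)^kd_j(a).
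\]
Then $\|a\|\le|a|_k=|a^*|_k$, and
\begin{equation}\label{onMj}
|b|_k\le j^k\|b\|\qquad\mbox{for $b\in M_j$.}
\end{equation}
Each $d_j$ is a continuous seminorm on $M$, so
$A_k:=\{a\in M\colon|a|_k<\infty\}$ is a Banach space. Writing
$ab-a_1b_1=a(b-b_1)+(a-a_1)b_1$ with almost best approximations
$a_1,b_1\in M_j$, we find $d_j(ab)\le\|a\|d_j(b)+2d_j(a)\|b\|$. Hence
$|ab|_k\le3|a|_k|b|_k$, and $A:=\bigcap_kA_k$ is a Fr\'echet $*$-algebra.
\end{numba}
\begin{la}\label{linear}
$A$ has bounded evolution. More precisely, $c=\Evol(\xi)$ satisfies
\[
|c(t)|_k\le\max\Big\{1,\;\sup_{s\in I}|\xi(s)|_k\Big\}
\qquad\mbox{for all $t\in I$, $k\in\N$.}
\]
\end{la}
\begin{proof}
The linear problem $c'=c\xi$, $c(0)=1$ has a unique solution in $M$ and in
each Banach algebra~$A_k$. These solutions coincide, so $c$ is a $C^1$-curve
in~$A$. Its values are invertible in~$M$ and $(cc^*)'=0$, so they are unitary.
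In particular, $d_0(c(t))=1$.

Let $j\ge1$ and $\ve>0$. Approximate $\xi$ by skew-adjoint elements of $M_j$
at the points of a fine partition of $I$, and interpolate linearly. This gives
$\eta\in C(I,\fu(M_j))$ with
$\sup_s\|\eta(s)-\xi(s)\|\le\sup_sd_j(\xi(s))+\ve$. The evolution $b$ of
$\eta$ is a unitary curve in~$M_j$, and
$\|b(t)-c(t)\|\le\sup_s\|\eta(s)-\xi(s)\|$ by (\ref{duh}). Letting $\ve\to0$,
we get $d_j(c(t))\le\sup_sd_j(\xi(s))$. The estimate follows.
\end{proof}
\begin{la}\label{shift}
There are unital $*$-endomorphisms $\sigma_t$ of $A$, for $t\in I$, such that
$\sigma_0=\id$ and $\sigma_1(A)$ commutes with~$M_1$. Moreover,
$t\mapsto\sigma_t(a)$ is a $C^1$-curve in $A$ for each $a\in A$, and there are
constants $C_k$ with
\[
|\sigma_t(a)|_k+|\partial_t\sigma_t(a)|_k\le C_k\,|a|_{k+3}.
\]
\end{la}
\begin{proof}
Let $v_j\in M_{j+1}$ be the self-adjoint unitary which exchanges the $j$-th
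and $(j+1)$-st tensor factors, and $x_j:=\frac{\pi i}2(1-v_j)$. Then $x_j$ is
skew-adjoint, $\|x_j\|=\pi$ and $e^{x_j}=v_j$. Put
\[
V_j(t):=e^{tx_1}e^{tx_2}\cdots e^{tx_j}\in M_{j+1},\qquad
\sigma_t(a):=V_j(t)\,a\,V_j(t)^*\quad\mbox{for $a\in M_j$.}
\]
As $x_{j+1}$ commutes with $M_j$, these definitions are compatible for
different~$j$. They extend to an isometric unital $*$-endomorphism $\sigma_t$
of~$M$, and $\sigma_0=\id$. The unitary $V_j(1)=v_1\cdots v_j$ permutes the
factors cyclically, so that $\sigma_1(a)=1\otimes a$ for $a\in M_j$. Hence
$\sigma_1(M)$ commutes with~$M_1$.

If $a\in M_j$, then $t\mapsto\sigma_t(a)$ is a smooth curve in $M_{j+1}$.
Since $\|V_j'(t)\|\le\pi j$, (\ref{onMj}) gives
\begin{equation}\label{piece}
|\sigma_t(a)|_k+|\partial_t\sigma_t(a)|_k\le(j+1)^k(1+2\pi j)\|a\|.
\end{equation}
For general $a\in A$, choose $b_j\in M_j$ with $\|a-b_j\|\le2d_j(a)$, and put
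$a_j:=b_j-b_{j-1}\in M_j$. Then $a=\sum_{j\ge1}a_j$ in $M$, and
$\|a_j\|\le4d_{j-1}(a)\le4j^{-k-3}|a|_{k+3}$ for every~$k$. By (\ref{piece}),
the series $\sum_j\sigma_t(a_j)$ converges absolutely in each $C^1(I,A_k)$,
with the required bound.
\end{proof}
\begin{numba}\label{seq}
Given integers $1=\lambda_1<\lambda_2<\cdots$, let $\cA$ consist of all
$a=(a_n)\in A^\N$ such that
\[
\|a\|_k:=\sup_{n\in\N}\,\lambda_n^{-1/k}|a_n|_k<\infty
\qquad\mbox{for all $k\in\N$.}
\]
These norms increase with $k$ and make $\cA$ a Fr\'echet space. As
$\|ab\|_k\le3\|a\|_{2k}\|b\|_{2k}$, it is a Fr\'echet $*$-algebra under
componentwise operations. The constant sequences give a continuous embedding
$M_1\sub\cA$. Note that
\begin{equation}\label{trunc}
\sup_{n\ge N}\lambda_n^{-1/k}|a_n|_k\le\lambda_N^{-1/(2k)}\|a\|_{2k}.
\end{equation}
Hence a bounded curve in $\cA$ is the uniform limit of its truncations, and so
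it is continuous if its components are. Likewise, it is $C^1$ if its
components are $C^1$ and their derivatives form a bounded curve in~$\cA$.
\end{numba}
\begin{prop}\label{algok}
$\cA$ has bounded evolution and a contraction.
\end{prop}
\begin{proof}
Given $\xi\in C(I,\fu(\cA))$, put $c:=(\Evol(\xi_n))_n$. By
Lemma~\ref{linear}, we have $\|c(t)\|_k\le\max\{1,\sup_s\|\xi(s)\|_k\}$. The
derivatives of the components form the bounded curve $c\xi$. So $c$ is $C^1$
by {\bf\ref{seq}}, and $\cA$ has bounded evolution.

Let $\sigma_t$ act componentwise on~$\cA$. Lemma~\ref{shift} gives
$\|\sigma_t(a)\|_k+\|\partial_t\sigma_t(a)\|_k\le2C_k\|a\|_{k+3}$. Thus
$a\mapsto(t\mapsto\sigma_t(a))$ is a continuous linear map
$\cA\to C^1(I,\cA)$. For $u\in\cA$ and a projection $e\in M_1$, put
\[
u[e]:=e\,\sigma_1(u)+1-e .
\]
Since $\sigma_1(u)$ commutes with $M_1$, the element $u[e]$ is unitary if $u$
is, and $u[e]\,u[e']=u[e+e']$ if $ee'=0$. Also $u[1]=\sigma_1(u)$.

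Choose mutually orthogonal projections $e_1,e_2,e_3\in M_1$ of infinite rank
with sum~$1$, and put $e_4:=e_1$. Both $e_i+e_{i+1}$ and $e_{i+1}$ have
infinite rank and infinite corank. They are therefore conjugate by a unitary,
which is the exponential of a skew-adjoint element of~$M_1$. So there are
smooth paths of projections $p_i\colon I\to M_1$ with $p_i(0)=e_i+e_{i+1}$ and
$p_i(1)=e_{i+1}$. Define
\[
\kappa(u)(t):=\sigma_t(u)\,\sigma_1(u)^*\prod_{i=1}^3
\Big(u[p_i(t)]\;u[e_{i+1}]^*\Big).
\]
Each factor is a continuous real affine function of $u$ with values in the
algebra $C^1(I,\cA)$. Hence $\kappa$ is smooth. Let $u$ be unitary. Then every
factor is unitary. At $t=0$, the product over $i$ is
$u[e_1]u[e_2]u[e_3]=\sigma_1(u)$, so $\kappa(u)(0)=u$. At $t=1$ it is~$1$, so
$\kappa(u)(1)=1$.
\end{proof}

\section{Only H\"older moduli force smoothness}\label{secmain}
By Propositions~\ref{lie} and~\ref{algok}, each sequence $(\lambda_n)$ as in
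{\bf\ref{seq}} yields a regular Fr\'echet--Lie group $H=U(\cB)$ with a global
chart. Identifying elements of $\cA$ with constant loops, we obtain an
injective homomorphism into the centre of~$H$,
\[
\gamma\colon\T\to H,\qquad\gamma(z):=(z^{\lambda_n}1)_{n\in\N}.
\]
Since $|1|_k=1$, we have
\begin{equation}\label{gam}
\|\gamma(z)-\gamma(w)\|_k\le2\sup_n\,\lambda_n^{-1/k}\min\{\lambda_n|z-w|,1\}.
\end{equation}
\begin{la}\label{nowhere}
$\gamma$ is nowhere differentiable.
\end{la}
\begin{proof}
Suppose that $t\mapsto\Phi(\gamma(e^{it}))$ is differentiable at~$t_0$. As
$\Psi$ is smooth, $t\mapsto\gamma(e^{it})$ is then differentiable at $t_0$
in~$\cB$, and hence in~$\cA$. Its derivative $a\in\cA$ must have the
components $a_n=i\lambda_ne^{i\lambda_nt_0}1$. But then
$\|a\|_2=\sup_n\lambda_n^{1/2}=\infty$, a contradiction.
\end{proof}
\begin{thm}\label{main}
For each modulus $\omega$, the conditions {\rm(a)}, {\rm(b)} and {\rm(c)} of
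the Main Theorem are equivalent. If they fail, then $(\lambda_n)$ can be
chosen so that the nowhere differentiable homomorphism $\gamma\colon\T\to H$
is $h_\omega$.
\end{thm}
\begin{proof}
If (a) holds, every $h_\omega$-map is $h_\alpha$, and (b) follows from
Theorem~\ref{known}\,(a). Clearly (b) implies~(c). Assume now that (a) fails.
By Lemma~\ref{nowhere}, it suffices to make $\gamma$ an $h_\omega$-map.

For each $n$, there are arbitrarily small $t>0$ with $\omega(t)\ge t^{1/n}$.
Starting from $\lambda_1=1$, choose for $n\ge2$ such a
$t\le1/(\lambda_{n-1}+1)$, and let $\lambda_n:=\lfloor1/t\rfloor$. Then
$\lambda_n>\lambda_{n-1}$ and $1/(2\lambda_n)\le t\le1/\lambda_n$, whence
\[
\omega(1/\lambda_n)\ge\omega(t)\ge{\textstyle\frac12}\lambda_n^{-1/n}.
\]
Consequently $D_k:=\sup_n\lambda_n^{-1/k}/\omega(1/\lambda_n)$ is finite for
each~$k$. Since $\omega$ is concave and non-decreasing with $\omega(0)=0$, we
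have $\min\{\lambda r,1\}\,\omega(1/\lambda)\le\omega(r)$ for all $\lambda>0$
and $r\ge0$. So (\ref{gam}) yields
\[
\|\gamma(z)-\gamma(w)\|_k\le2D_k\,\omega(|z-w|)
\qquad\mbox{for all $z,w\in\T$ and $k\in\N$.}
\]
A smooth curve $c$ in $\T$ is locally Lipschitz, and
$\omega(Lr)\le L\omega(r)$ for $L\ge1$. Hence $\gamma\circ c$ is an
$H_\omega$-curve in~$\cB$; in particular, it is continuous in~$H$. Any chart
$\psi$ of $H$ is the restriction of the smooth map $\psi\circ\Psi\circ\Phi$,
defined on an open subset of~$\cB$. Therefore $\psi\circ\gamma\circ c$ is
$H_\omega$ as well, and $\gamma$ is $h_\omega$.
\end{proof}
The same group answers some related questions. Part (c) concerns the problem
of small torsion subgroups recorded in \cite{SMA}.
\begin{cor}
For $H$ and $\gamma$ as above, the following holds:
\begin{itemize}
\item[\rm(a)] For each continuous seminorm on $E$, the map $\Phi\circ\gamma$
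is H\"older continuous with some exponent. Thus the exponent in
Theorem~{\rm\ref{known}} cannot be allowed to depend on the seminorm.
\item[\rm(b)] The topological group $\T\times H$ carries two different regular
Fr\'echet--Lie group structures.
\item[\rm(c)] Every identity neighbourhood of $H$ contains a circle group, and
hence non-trivial finite subgroups.
\end{itemize}
\end{cor}
\begin{proof}
(a) By (\ref{gam}), $\|\gamma(z)-\gamma(w)\|_k\le2|z-w|^{1/k}$. Now apply
{\bf\ref{taylor}} to $\Phi$ and use the compactness of~$\T$.

(b) As $\gamma$ is continuous and central, $(z,y)\mapsto(z,\gamma(z)y)$ is an
automorphism of the topological group $\T\times H$. It is not smooth, so it
transports the product structure to a different one.

(c) The sequences with an entry $z1$, $z\in\T$, in position $n$ and $1$
elsewhere form a circle group. Its elements $u$ satisfy
$\|u-1\|_k\le2\lambda_n^{-1/k}$, which tends to $0$ as $n\to\infty$.
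\end{proof}
\begin{rem}
The target in Theorem~\ref{main} can be replaced by a separable one. Identify
$H$ and $L(H)$ with~$E$, using the global chart translated so that $1$
corresponds to~$0$. Let $E_1$ be the closed span of $\gamma(\T)$. Let
$E_{n+1}$ be the closed span of the group products $xy^{-1}$ with
$x,y\in E_n$, together with $\evol(C^\infty(I,E_n))$. These spaces increase
and are separable. The closure $F$ of their union is both a linear subspace
and a subgroup, hence a Lie group containing $\gamma(\T)$. Polynomials with
coefficients in $\bigcup_nE_n$ are dense in $C^\infty(I,F)$, so $\evol$ maps
this space into~$F$. Applying this to $s\mapsto t\,\xi(ts)$ for $t\in I$, we
see that the whole evolution of each $\xi\in C^\infty(I,F)$ stays in~$F$. Thus
$F$ is regular.

We do not know whether the target can be chosen nuclear or analytic.
\end{rem}

\end{document}
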